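\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ssm}{\smallsetminus}
\newcommand{\vre}{\varepsilon}
\newcommand{\tE}{\widetilde E}
\newcommand{\tB}{\widetilde B}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\vol}{vol}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

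\begin{document}
\title[Dimension drop for ergodic actions]{The dimension drop conjecture for ergodic actions on homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{Primary: 37A17, 37A25; Secondary: 11J13.}

\begin{abstract}
Let $\Gamma$ be a lattice in a connected Lie group $G$, and let $F$ be any subsemigroup of $G$ acting ergodically on $X=G/\Gamma$. We prove that the points whose $F$-orbit avoids a given non-empty open set form a set of Hausdorff dimension less than $\dim X$. This settles the Dimension Drop Conjecture for ergodic actions; without ergodicity it is false. For the flow $\diag(e^{nt}I_m,e^{-mt}I_n)$ on the space of lattices we also bound the codimension from both sides. This removes the logarithm from an estimate of Kleinbock and Mirzadeh for neighborhoods of submanifolds, gives the exact asymptotics for small balls, and determines the order of the codimension of the set of $c$-Dirichlet improvable matrices as $c\to1$.
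\end{abstract}
\maketitle

\section{Introduction}

Throughout the paper $G$ is a connected Lie group of dimension $d\ge1$, $\Gamma$ is a lattice in $G$, and $\mu$ is the invariant probability measure on $X=G/\Gamma$. For $F\subset G$ and an open $U\subset X$ put
$$E(F,U):=\{x\in X: Fx\cap U=\varnothing\},\qquad \tE(F,U):=\bigcup_{\text{compact }Q\subset G}E(F\ssm Q,U),$$
the second set being considered for unbounded $F$ only. We write $\dim$ and $\codim$ for Hausdorff dimension and codimension.

Following a question of Mirzakhani, Kleinbock and Mirzadeh \cite{KM2,KM3} stated the \emph{Dimension Drop Conjecture}: for a subsemigroup $F$, a set $E(F,U)$ of measure zero has dimension less than $d$. One has to assume something like ergodicity here. Indeed, if $X=X_1\times\R/\Z$, $F$ acts on the first factor only, and $K\subset\R/\Z$ is a compact null set of dimension one, then $X_1\times K$ is a counterexample. For ergodic flows the conjecture has been established in the following situations:
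\begin{itemize}
\item the flow is quasiunipotent, by Ratner's theorems, see \cite{DM,St};
\item $X$ is compact and $\mu$ is the only measure of maximal entropy; see \cite{KM1} for an effective version under exponential mixing;
\item $G$ is simple of real rank one \cite{EKP};
\item the flow is given by \eqref{setup} below \cite{KM2};
\item the flow is $\Ad$-diagonalizable and $X$ is a product of irreducible quotients of semisimple groups without compact factors, the flow being unbounded in each of them \cite{KM3}. The same paper gives an abstract criterion based on effective equidistribution.
\end{itemize}
Guan and Shi \cite{GS} proved dimension drop for divergent trajectories of an arbitrary flow. Recently Kim and Mor \cite{KiM} obtained large deviation estimates for exponentially mixing diagonalizable translations of semisimple quotients.

Our first result covers all ergodic actions.

\begin{thm}\label{main}
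Let $F$ be a subsemigroup of $G$ acting ergodically on $(X,\mu)$, and let $U\subset X$ be open and non-empty. Then $\dim E(F,U)<\dim X$. If $F$ is unbounded, then also $\dim\tE(F,U)<\dim X$.
\end{thm}

Thus $G$ need not be semisimple, the elements of $F$ need not be diagonalizable, and no mixing is required. It may even happen that no single element of $F$ is ergodic.

Next we turn to the size of the drop, in the setting of \cite{KM2}:
\begin{equation}\label{setup}
G=\SL_{m+n}(\R),\quad\Gamma=\SL_{m+n}(\Z),\quad g_t=\diag(e^{nt}I_m,e^{-mt}I_n).
\end{equation}
Put $h_s:=\left(\begin{smallmatrix}I_m&s\\0&I_n\end{smallmatrix}\right)$ for $s\in M_{m,n}=M_{m,n}(\R)$. Let $\cT=a\Z_+$ if $a>0$, let $\cT=[0,\infty)$ if $a=0$, and set $F_a^+:=\{g_t:t\in\cT\}$. We use the right-invariant metric on $G$ given by the Hilbert--Schmidt norm, the induced metric on $X$, and the notation
$$\sigma_\rho U:=\{x:\dist(x,X\ssm U)>\rho\},\qquad\partial_\rho U:=\{x:\dist(x,U)<\rho\}.$$
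The main theorem of \cite{KM2} says that for $a>0$
\begin{equation}\label{old}
\codim\tE(F_a^+,U)\gg\frac{\mu(U)}{\log(1/\rho)}
\end{equation}
whenever $\rho\ll\min(\mu(U),e^{-a})$ is so small that $\mu(\sigma_\rho U)\ge\mu(U)/2$. The concluding section of \cite{KM2} conjectures that the logarithm is superfluous for small holes, and asks for a complementary bound. Now, the set
$$U_T:=\bigcup_{t\in\cT,\ t<T}g_{-t}U\qquad(0<T\in\cT)$$
defines the same set $\tE$ as $U$ does, while its measure tends to $1$ as $T\to\infty$. So $\mu(U)$ alone cannot control the codimension. The right quantity turns out to be $\mu(U_T)/T$.

\begin{thm}\label{two}
Assume \eqref{setup}. There is $C=C(m,n)$ with the following property. Let $a\ge0$, $0<T\in\cT$, $0<\rho<1/2$, $x\in X$, let $U\subset X$ be open, and let $\delta_U$ be either of the numbers
$$\codim\tE(F_a^+,U),\qquad\codim\{s\in M_{m,n}:h_sx\in\tE(F_a^+,U)\}.$$
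\begin{itemize}
\item[\rm(a)] One always has
$$\delta_U\ge\frac{\mu\big((\sigma_\rho U)_T\big)-\rho}{(m+n)T+C\big(a+\log(1/\rho)\big)}.$$
\item[\rm(b)] If $T\ge C\log(1/\rho)$ and $q:=\mu\big((\partial_\rho U)_T\big)+\rho\le1/5$, then
$$\delta_U\le\frac{q+4q^2}{(m+n)T}.$$
\end{itemize}
\end{thm}

The case $T=a$ of (a) is \eqref{old}. For $T$ much larger than $\log(1/\rho)$ the two bounds have the same leading constant, which leads to the following.

\begin{cor}\label{holes}
Fix $a>0$, and let $\delta_U$ be as in Theorem \ref{two}. Then, as $\vre\to0$:
\begin{itemize}
\item[\rm(a)] $\delta_{\partial_\vre S}\asymp_{S,a}\vre^{d-k}$ for every compact embedded smooth submanifold $S\subset X$ of dimension $k<d$, possibly with boundary;
\item[\rm(b)] for every $z\in X$,
$$\delta_{B(z,\vre)}=\big(\vartheta(z)+o(1)\big)\frac{\mu\big(B(z,\vre)\big)}{(m+n)a}.$$
Here $\vartheta(z)=1$ if $z$ is not $g_a$-periodic. If $\tau\in a\N$ is the least period of $z$, then $\vartheta(z)=1-\vol(\mathfrak B\cap\Ad(g_\tau)\mathfrak B)/\vol(\mathfrak B)$, where $\mathfrak B$ is the unit ball in the Lie algebra of $G$.
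\end{itemize}
\end{cor}

The earlier estimate \cite[Corollary 1.3]{KM2} was $\delta_{\partial_\vre S}\gg\vre^{d-k}/\log(1/\vre)$. Part (b) is an analogue of the formula of Ferguson and Pollicott \cite{FP} for conformal repellers. When the hole is a neighborhood of the cusp, first order asymptotics are due to Hensley \cite{He} and Simmons \cite{Si}.

We also give an application to Diophantine approximation. Let $\mathbf{DI}_{m,n}(c)$ be the set of $s\in M_{m,n}$ such that for all large $N$ there are $\mathbf p\in\Z^m$, $\mathbf q\in\Z^n$ with $\|s\mathbf q-\mathbf p\|_\infty<cN^{-n/m}$ and $0<\|\mathbf q\|_\infty\le N$. For $c<1$ its codimension is positive by \cite{KM2}. Combining Theorem \ref{two} with measure estimates from \cite{KSY,SY}, we find its order.

\begin{thm}\label{di}
Put $\chi=m+n$. As $c\to1^-$,
$$\codim\mathbf{DI}_{m,n}(c)\asymp_{m,n}(1-c)^{(\chi^2+\chi-4)/2}\Big(\log\frac1{1-c}\Big)^{\chi(\chi-1)/2}.$$
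\end{thm}

Here is the plan. In \S\S\ref{s2}--\ref{s4} we study one element $g\in G$, ergodic or not. Outside sets of positive codimension, the empirical measures of its orbits are almost invariant in the unstable direction (\S\ref{s2}), lose little mass (\S\ref{s3}), and have additional invariance on the zero entropy factor (\S\ref{s4}). In \S\ref{s5} a compactness argument turns this into a local dimension bound. In \S\ref{s6} we use that bound to make a hypothetical counterexample invariant under larger and larger normal subgroups, until a contradiction is reached. Theorem \ref{two} is proved independently in \S\ref{s7}, and its applications in \S\ref{s8}.

\section{Almost invariance in the unstable direction}\label{s2}

Fix a right-invariant Riemannian metric on $G$. Then $\dist(wx,x)\le\dist(w,e)$, and the map $x\mapsto wx$ is $\|\Ad w\|$-Lipschitz on $X$. Call $Z\subset X$ \emph{thin} if $\dim Z<d$; a finite union of thin sets is thin. A linear map is \emph{elliptic} if it generates a bounded group.

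Fix $g\in G$. Let $\fh$ and $\fh^-$ be the sums of the generalized eigenspaces of $\Ad g$ in the Lie algebra $\fg$ of $G$ for eigenvalues of modulus $>1$ and $<1$ respectively. They generate an ideal $\fm$. By the Jordan decomposition in $\operatorname{Aut}(\fg)$,
$$\Ad g=\zeta\exp(D),$$
where $\zeta$ is an elliptic automorphism, $D$ is a derivation with real eigenvalues, and both are polynomials in $\Ad g$. Let $\fn\supset\fm$ be the ideal generated by $D\fg$. Then $\Ad g$ is elliptic on $\fg/\fn$. Denote by $H$, $M$ and $N=N_g$ the connected subgroups with Lie algebras $\fh$, $\fm$ and $\fn$. (The last one is the group appearing in the Mautner phenomenon \cite{Mo}.) They do not change when $g$ is replaced by a positive power.

Until the end of \S\ref{s5} we assume that $G$ is simply connected, so that $M$ and $N$ are closed. This is harmless, since passing to the universal cover changes neither $X$ nor the action. Put
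$$A_T\psi(x):=\frac1T\sum_{j=0}^{T-1}\psi(g^jx).$$

\begin{lem}\label{cantelli}
Let $\psi$ be a bounded Lipschitz function on $X$ and let $\vre,c>0$. Suppose that $\mu\{x\in K:|A_T\psi(x)|>\vre\}\ll_Ke^{-cT}$ for every compact $K\subset X$. Then $\{x:\limsup_T|A_T\psi(x)|>2\vre\}$ is thin.
\end{lem}

\begin{proof}
There is $\lambda>c$ such that for large $T$ the function $A_T\psi$ varies by less than $\vre$ on balls of radius $r_T=e^{-\lambda T}$. A maximal $r_T$-separated subset of $\{x\in K:|A_T\psi(x)|>2\vre\}$ thus has $\ll_Ke^{-cT}r_T^{-d}$ points. By the Hausdorff--Cantelli lemma the set in question has dimension at most $d-c/\lambda$.
\end{proof}

As in \cite{KKLM,KiM}, we model orbits by a random walk. Fix $k\in\N$ and an open ball $\Omega\subset H$ of radius $\eta$ around $e$. Let $u_1,u_2,\dots$ be independent and uniformly distributed in $\Omega$ with respect to Haar measure. Starting from a point $x_0$ independent of them, put
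$$x_j:=g^ku_jx_{j-1},\qquad w_j:=\cdots(g^{-2k}u_{j+3}g^{2k})(g^{-k}u_{j+2}g^k)u_{j+1}.$$
Conjugation by $g^{-j}$ contracts $H$ exponentially. Hence the products converge, and for all $j\ge0$
\begin{equation}\label{shadow}
g^{jk}w_0x_0=w_jx_j,\qquad\dist(w_j,e)\le C_g\eta,
\end{equation}
where $C_g$ does not depend on $k$ or $\eta$.

\begin{prop}\label{inv}
For any $\psi\in C_c^\infty(X)$, $h\in H$ and $\vre>0$, the set $\{x:\limsup_T|A_T(\psi\circ h-\psi)(x)|>\vre\}$ is thin.
\end{prop}

\begin{proof}
Put $\Phi=\psi\circ h-\psi$, and choose $\eta$ so that $\Phi$ varies by less than $\vre$ over distances at most $C_g\eta$. Since $hg^ku=g^k(g^{-k}hg^k)u$, the conditional expectation of $\Phi(x_j)$ given the past has absolute value at most
$$\|\psi\|_\infty\,\frac{\vol\big((g^{-k}hg^k)\Omega\,\triangle\,\Omega\big)}{\vol(\Omega)}.$$
Fix $k$ so large that this is less than $\vre$. By Azuma's inequality there is $c>0$ such that $|\sum_{j=1}^J\Phi(x_j)|>2\vre J$ has probability at most $2e^{-cJ}$. Let $x_0$ have law $\mu$. Then so does $w_0x_0$, and \eqref{shadow} gives
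$$\mu\Big\{x:\Big|\sum_{j=1}^J\Phi(g^{jk}x)\Big|>3\vre J\Big\}\le2e^{-cJ}.$$
Applying this to $x,gx,\dots,g^{k-1}x$ we get $\mu\{|A_T\Phi|>4\vre\}\ll e^{-cT/k}$. Since $\vre$ is arbitrary, Lemma \ref{cantelli} finishes the proof.
\end{proof}

Unipotent invariance of limit measures is used for almost every orbit in \cite{CE,Sh}. To exploit it we need the next lemma. It is a version of known facts \cite{MT,Mz}, and we prove it because $g$ need not be diagonalizable.

\begin{lem}\label{HM}
A probability measure $\nu$ on $X$ invariant under $g$ and $H$ is $M$-invariant.
\end{lem}

\begin{proof}
The elements of $H$ are $\Ad$-unipotent. By Ratner's theorem \cite{R1}, each $H$-ergodic probability measure $\omega$ is the $L$-invariant measure on a closed orbit of the identity component $L\supset H$ of its stabilizer. Let $v(\omega)\in(0,\infty)$ be the Riemannian volume of this orbit. The ratio $v(g^j_*\omega)/v(\omega)$ is the Jacobian of the restriction of $\Ad g^j$ to the Lie algebra $\fl$ of $L$. Since $g$ normalizes $H$, it preserves the $H$-ergodic decomposition of $\nu$. By Poincar\'e recurrence, for almost every component $\omega$ these Jacobians are bounded along a sequence $j\to+\infty$.

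As $G$ is unimodular, they equal the Jacobians of the contragredient maps on the annihilator $\fl^\perp\subset\fh^\perp$. All eigenvalues of the contragredient of $\Ad g$ on $\fh^\perp$ have modulus at least $1$, and those of modulus $1$ correspond to $(\fh+\fh^-)^\perp$. If $\fl^\perp$ were not contained in this subspace, then its top exterior power would have an expanding component, and the Jacobians would tend to infinity. So $\fl\supset\fh+\fh^-$, and $L\supset M$.
\end{proof}

\section{Non-escape of mass}\label{s3}

Let $G'$ be the largest center-free semisimple quotient of $G$ without compact factors. The image $\Gamma'$ of $\Gamma$ is a lattice in $G'$, and the map $X\to G'/\Gamma'$ is proper; see \cite[Lemma 6.1]{BQ} or \cite[\S2]{GS}. By \cite[Theorem 5.22]{Rag}, $G'$ is a product of groups $G_i$ such that $\Gamma'$ has finite index in a product of irreducible lattices $\Gamma_i\subset G_i$. We obtain equivariant submersions
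$$p_i:X\to X_i:=G_i/\Gamma_i,$$
whose product is a proper map.

We will use the following property of the Eskin--Margulis height function \cite{EM}.

\begin{thm}[{\cite[\S4, Lemma 4.3]{GS}}]\label{height}
Suppose $X_i$ is not compact. Let $\{f_t\}\subset G_i$ be the product of a non-trivial $\R$-diagonalizable one-parameter subgroup and a unipotent one commuting with it. Then there are $k\in\N$, a ball $\Omega$ around $e$ in the unstable horospherical subgroup of $f_1$, constants $0<c<1$, $b>0$, and a proper continuous function $\varphi:X_i\to[0,\infty)$ such that
$$\frac1{\vol(\Omega)}\int_\Omega\varphi(f_kuy)\,du\le c\varphi(y)+b\qquad\text{for all }y\in X_i.$$
\end{thm}

\begin{prop}\label{escape}
Suppose that the image of $g$ in $G_i$ is not quasiunipotent. For every $\vre>0$ there is a compact $K\subset X_i$ such that the set of $x\in X$ with
$$\limsup_{T\to\infty}\tfrac1T\#\{0\le j<T:p_i(g^jx)\notin K\}>\vre$$
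is thin.
\end{prop}

\begin{proof}
Preimages under submersions preserve positivity of codimension. So we may assume that $X=X_i$, and that it is not compact. The elliptic part of $g$ lies in $G_i$, commutes with $g$ and generates a bounded group. Discarding it, we may assume that $g=f_1$ is as in Theorem \ref{height}.

Run the random walk with $k$ and $\Omega$ from that theorem, and put $v=1+\varphi/R$. The conditional expectation of $v(x_j)$ is at most $(1+b/R)v(x_{j-1})$. If $\varphi(x_{j-1})\ge R$, it is at most $\frac{1+c}2(1+b/R)v(x_{j-1})$. Writing $n_J=\#\{0\le j<J:\varphi(x_j)\ge R\}$, we get by induction
$$\mathbb E\Big[v(x_J)\Big(\frac2{1+c}\Big)^{n_J}\,\Big|\,x_0\Big]\le(1+b/R)^Jv(x_0).$$
Fix $R$ large enough in terms of $\vre$. Then the probability that $n_J>\vre J$ is at most $v(x_0)e^{-c'J}$, where $c'>0$ does not depend on $x_0$.

By \eqref{shadow} there is a compact set $K_1$ containing $g^{jk+l}w_0x_0$ whenever $\varphi(x_j)<R$ and $0\le l<k$. Take a Lipschitz function $0\le\psi\le1$ which vanishes on $K_1$ and equals $1$ outside a compact set $K$. Given a compact set $K_0$, let $x_0$ be uniformly distributed in the $(C_g\eta+1)$-neighborhood of $K_0$. Then the law of $w_0x_0$ dominates a positive multiple of $\mu|_{K_0}$. Hence $\mu\{x\in K_0:A_T\psi(x)>2\vre\}\ll_{K_0}e^{-c'T/k}$. Since $\vre$ is arbitrary, Lemma \ref{cantelli} applies.
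\end{proof}

\section{Orbits on the zero entropy factor}\label{s4}

Put $\Lambda:=\overline{M\Gamma}$ and $Y:=G/\Lambda$, and let $\pi:X\to Y$ be the projection. Weak convergence of probability measures will always be tested on bounded continuous functions. Replacing $g$ by a power, we may assume that the closure $\T$ of $\{\zeta^j:j\in\Z\}$ is connected. We do so in this section.

\begin{prop}\label{zero}
There is $\Sigma\subset X$ with $\dim\Sigma\le d-1$ such that for each $x\notin\Sigma$ the measures $\frac1T\sum_{j=0}^{T-1}\delta_{\pi(g^jx)}$ converge weakly to an $N$-invariant probability measure on $Y$.
\end{prop}

We will reduce this to unipotent flows, in the spirit of \cite{St}, and use Ratner's theorems in the following form (\cite{R2}; see \cite[Theorem 1.1]{R1} and \cite{DM} for countability).

\begin{thm}\label{ratner}
For any lattice $\Gamma_1$ in a connected Lie group $G_1$ there is a countable family of closed connected subgroups with the following property. Every $\Ad$-unipotent one-parameter subgroup $\{u_t\}$ is contained in a member $L$ of the family such that $\{u_t\Gamma_1\}_{t\ge0}$ is equidistributed with respect to an $L$-invariant probability measure on $L\Gamma_1/\Gamma_1$.
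\end{thm}

\begin{proof}[Proof of Proposition \ref{zero}]
\emph{Step 1: a suspension.} Let $A=\T\times\R$ act on $G$ by the automorphisms with derivatives $\xi\exp(tD)$, $(\xi,t)\in A$, and form $G^\sharp=A\ltimes G$. The subgroups $M$ and $N$ are normal in $G^\sharp$. Denote by $\{b_t\}$ the factor $\R$ of $A$, and identify its generator with $D$. Put $b=\zeta b_1$. The element $g^{-1}b$ centralizes $G$. Together with $\Lambda$ it generates a closed subgroup $\Lambda^\sharp$, with the same identity component $L_0\supset M$ as $\Lambda$.

The space $Y^\sharp=G^\sharp/\Lambda^\sharp$ fibers over the compact group $A/\langle b\rangle$ with fiber $Y$, so it has a finite invariant measure. On the fiber $Y$ the element $b$ acts as $g$. Every point of $Y^\sharp$ is uniquely written as $\xi b_sy$ with $\xi\in\T$, $0\le s<1$, $y\in Y$.

\emph{Step 2: the flow $b_t$.} The maps $\Ad b_t$ are unipotent on $\fg^\sharp/\fm$. We use the recurrence argument of Dani \cite{Da}. The map $z\Lambda^\sharp\mapsto\Ad(z)\fl_0/\fm$ from $Y^\sharp$ to a Grassmannian is continuous and equivariant. Recurrent points of a unipotent flow on a Grassmannian are fixed. By Poincar\'e recurrence and continuity, the whole image is therefore fixed by $b_t$. In other words, for every $z\in G^\sharp$ the group $\{z^{-1}b_tz\}$ lies in the identity component $P^0$ of the normalizer $P\supset\Lambda^\sharp$ of $L_0$.

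By \cite[Lemma 1.6]{Rag}, $P/\Lambda^\sharp$ has a finite invariant measure. Hence $(P^0\cap\Lambda^\sharp)/L_0$ is a lattice in $P^0/L_0$. The image of $z^{-1}b_tz$ in $P^0/L_0$ is $\Ad$-unipotent, because $L_0\supset M$. Theorem \ref{ratner} now gives a countable family of subgroups $L\subset P^0$ with the following property. For each $z\in G$ there is $L$ such that $\Ad(z^{-1})D\in\fl$, and the trajectory $b_tz\Lambda^\sharp=z(z^{-1}b_tz)\Lambda^\sharp$ is equidistributed with respect to a $zLz^{-1}$-invariant probability measure $\omega$.

The set $\Sigma_L=\{z\in G:\Ad(z^{-1})D\in\fl\}$ is real analytic, so either it has dimension at most $d-1$ or it equals $G$. In the latter case the span of $\Ad(G)D$ is an $\Ad(G)$-invariant subspace of $\fl$ containing $D\fg$, and thus $L\supset N$. Let $\Sigma$ be the image in $X$ of the union of the proper sets $\Sigma_L$. For $z\Gamma\notin\Sigma$ the measure $\omega$ is $N$-invariant.

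\emph{Step 3: back to $g$.} Fix a non-negative continuous function $\beta$ of integral $1$ with compact support in $(0,1)$. For a bounded continuous $\psi$ on $Y$ put $\psi^\sharp(\xi b_sy)=\beta(s)\psi(y)$. This is a bounded continuous function on $Y^\sharp$. Since $b_{j+s}y=\zeta^{-j}b_sg^jy$, for $y=z\Lambda$ we have
$$\frac1T\sum_{j=0}^{T-1}\psi(g^jy)=\frac1T\int_0^T\psi^\sharp(b_ty)\,dt\longrightarrow\omega(\psi^\sharp).$$
The group $N$ acts trivially on $A/\langle b\rangle$, so it preserves almost all conditional measures of $\omega$ on the fibers $\xi b_sY$. As $\xi b_s$ normalizes $N$, their pullbacks to $Y$ are $N$-invariant too. The probability measure $\psi\mapsto\omega(\psi^\sharp)$ is an average of these pullbacks.
\end{proof}

\section{A local dimension bound}\label{s5}

We will use the following observation several times. Let $N'$ be a closed normal subgroup of $G$, and let $S$ be a subgroup whose adjoint action on $\fg/\fn'$ is bounded. Then
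\begin{equation}\label{nbhd}
\begin{gathered}
\text{there are arbitrarily small symmetric open neighborhoods $B$ of $e$}\\
\text{such that $BN'$ is normalized by $S$.}
\end{gathered}
\end{equation}
Indeed, intersect a given symmetric neighborhood with the preimage of a much smaller symmetric $S$-invariant neighborhood of $e$ in $G/N'$.

Denote by $E_g(U)$ the set of $x\in X$ such that $g^jx\notin U$ for all large $j$.

\begin{prop}\label{local}
For any $g\in G$ and any non-empty open $U\subset X$ there is a non-empty $N_g$-invariant open set $V$ such that $V\cap E_g(U)$ is thin.
\end{prop}

\begin{proof}
Replacing $g$ by a power only enlarges $E_g(U)$, so we may use Proposition \ref{zero}. Pick $x_*\in U$ and a bounded $B$ as in \eqref{nbhd}, for $N'=N$ and $S=\langle g\rangle$, with $B^4x_*\subset U$. Put $V=BNx_*$.

\emph{Step 1: recurrence.} The sets $g^jV=BNg^jx_*$, $j\in\Z$, have equal positive measure, so a maximal disjoint family of them is finite. It follows that for some $R$, any $R$ consecutive integers include one with $g^jV\cap V\ne\varnothing$. For such $j$ we have $g^jx_*\in B^2Nx_*$, whence $g^jV\subset B^3Nx_*$. Thus
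\begin{equation}\label{synd}
\text{each orbit meeting $V$ visits $B^3Nx_*$ within any $R$ consecutive steps.}
\end{equation}

\emph{Step 2: tightness.} We claim that for every $l\in\N$ there are a compact set $K_l\subset X$ and a thin set $Z_l$ such that, for $x\in V\ssm Z_l$, the upper frequency of visits of $g^jx$ to $X\ssm K_l$ is less than $1/l$. By properness it is enough to check the same for each $X_i$. In view of Proposition \ref{escape}, assume that $g$ is quasiunipotent in $G_i$. Then $M$ maps trivially to $G_i$, so $p_i$ factors through $Y$. Let $N_i$ be the image of $N$ in $G_i$.

If $N_i$ is trivial, then by \eqref{synd} all the points $p_i(g^jx)$, $x\in V$, lie in one compact set. Otherwise $N_i\Gamma_i$ is dense in $G_i$, by irreducibility. In this case Haar measure is the only $N_i$-invariant probability measure on $X_i$: convolving such a measure with a bump function on $G_i$ gives a continuous $N_i$-invariant density, which must be constant. So by Proposition \ref{zero} the sequence $p_i(g^jx)$ is equidistributed in $X_i$ for $x\notin\Sigma$. The claim follows.

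\emph{Step 3: passing to the limit.} Suppose that $V\cap E_g(U)$ is not thin. Let $\Phi_1,\Phi_2,\dots$ list the functions $\psi\circ h-\psi$, where $\psi$ and $h$ run through countable dense subsets of $C_c^\infty(X)$ (in the uniform norm) and of $H$. For each $k$ choose $y_k\in V\cap E_g(U)$ outside $\Sigma,Z_1,\dots,Z_k$, and outside the thin sets given by Proposition \ref{inv} for $\Phi_1,\dots,\Phi_k$ with $\vre=1/k$. Then choose $T_k\ge k$ so large that $\nu_k=\frac1{T_k}\sum_{j<T_k}\delta_{g^jy_k}$ satisfies
$$\nu_k(U)\le1/k,\qquad\nu_k(X\ssm K_l)\le1/l,\qquad|\nu_k(\Phi_l)|\le2/k\qquad(l\le k),$$
and $\pi_*\nu_k$ is within $1/k$ of an $N$-invariant probability measure in the L\'evy--Prokhorov metric.

The sequence $\nu_k$ is tight. Let $\nu$ be a weak limit point. It is a probability measure invariant under $g$ and $H$, we have $\nu(U)=0$, and $\pi_*\nu$ is $N$-invariant. By Lemma \ref{HM}, $\nu$ is $M$-invariant. The set $MU$ is covered by countably many $M$-translates of $U$, so $\nu(MU)=0$. Since $U$ is open, $MU=\pi^{-1}(\pi U)$, and hence $\pi_*\nu(\pi U)=0$. In the same way the $N$-invariance of $\pi_*\nu$ gives $\nu(NU)=0$. But by \eqref{synd} the closure of $B^3Nx_*$ has $\nu$-measure at least $1/R$, and it is contained in $B^4Nx_*\subset NU$. This is a contradiction.
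\end{proof}

\section{Proposition \ref{local} $\Rightarrow$ Theorem \ref{main}}\label{s6}

From now on $G$ need not be simply connected. A linear group consisting of elliptic elements can be unbounded \cite{Ba}, so we need a criterion for boundedness.

\begin{lem}\label{elliptic}
Let $S$ be a closed subgroup of a connected Lie group $G$. Then $\Ad(S)$ is bounded in each of the following cases:
\begin{itemize}
\item[\rm(a)] every element of $S$ generates a relatively compact subgroup;
\item[\rm(b)] $S$ contains the center of $G$, and $\Ad(S)$ consists of elliptic elements.
\end{itemize}
\end{lem}

\begin{proof}
We first show:
\begin{itemize}
\item[$(*)$] a real linear group $A$ of elliptic elements is bounded if it has a bounded normal subgroup $A_1$ with $A/A_1$ abelian or torsion.
\end{itemize}
The group $\overline{A_1}$ is compact, hence real algebraic. Its normalizer thus has an algebraic representation with kernel $\overline{A_1}$ and closed image, and this representation is a proper map. The image of $A$ consists of elliptic elements. It has an abelian subgroup of finite index, by the Jordan--Schur theorem in the torsion case. Commuting elliptic elements are simultaneously diagonalizable over $\mathbb C$, so the image is bounded. This proves $(*)$.

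In case (a), the identity component $S^0$ has no closed subgroup isomorphic to $\R$, so it is compact by the Iwasawa--Malcev theorem. The discrete group $S/S^0$ is torsion, and $(*)$ applies.

In case (b), $A=\Ad(S)$ is closed in $\Ad(G)$ for the Lie group topology of the latter. The commutator subgroup of $\Ad(G)$ is closed in $\GL(\fg)$, because its Lie algebra is algebraic \cite[Corollary 7.9]{Bo}. Its intersection $A_1$ with $A$ is therefore a closed subgroup of $\GL(\fg)$ consisting of elliptic elements. As in (a), $A_1^0$ is compact and $A_1/A_1^0$ is torsion, so $A_1$ is bounded by $(*)$. Since $A/A_1$ is abelian, $(*)$ applies once more.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For a closed set $E\subset X$ let $S(E)=\{f\in G:fE\subset E\}$. This is a closed semigroup containing $e$. Call $E$ \emph{bad} if $E\ne X$, $\dim E=d$, and $S(E)$ acts ergodically. The set $E(F,U)$ is closed, differs from $X$, and satisfies $S(E(F,U))\supset F$. So the first assertion will follow if there are no bad sets.

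Suppose there are. Among all pairs consisting of a bad set $E$ and a closed connected normal subgroup $N\subset S(E)$ of $G$, choose one with $\dim N$ maximal. Let $Z\subset G$ be the preimage of the center of $G/N$.

\emph{Step 1: we may assume that $Z\subset S(E)$.} The set $\overline{ZE}$ is invariant under $Z$ and $S(E)$, so we only need to show that it is not $X$. By ergodicity there is a point $x$ with dense $S(E)$-orbit. Suppose that $x=\lim z_iy_i$ with $z_i\in Z$, $y_i\in E$. For $f\in S(E)$ we have $fz_iy_i\in z_iNfE\subset z_iE$. Thus, for any symmetric open neighborhood $B$ of $e$, every point of $X$ lies in $Bz_iE=z_iBE$ for all large $i$. This forces $\mu(BE)=1$, which is false for small $B$.

Write $S=S(E)$.

\emph{Step 2: $N_g\subset N$ for every $g\in S$.} Apply Proposition \ref{local} to $g$ and $X\ssm E$. We get a non-empty $N_g$-invariant open set $V$ with $V\cap E$ thin. The open set $W=\bigcup_{f\in S}f^{-1}V$ is $N_g$-invariant, since $N_g$ is normal. It is a union of countably many of the sets $f^{-1}V$, and $f^{-1}V\cap E\subset f^{-1}(V\cap E)$. Hence
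$$\dim(W\cap E)\le\dim(V\cap E)<d.$$
So $X\ssm W$ is a proper closed set of dimension $d$, invariant under $S$ and $N_g$. It is bad, and the maximality of $\dim N$ gives $\overline{NN_g}=N$. In particular, $\Ad g$ is elliptic on $\fg/\fn$.

\emph{Step 3: $S$ is a group.} Let $g\in S$ and $x\in E$, and take $B$ as in \eqref{nbhd} for $N$ and $\langle g\rangle$. By Poincar\'e recurrence, $g^jBNx=BNg^jx$ meets $BNx$ for some $j\ge1$. Hence $x\in B^2Ng^jx\subset B^2gE$. Since $B$ is arbitrarily small, $x\in gE$. Thus $gE=E$.

Now Lemma \ref{elliptic}(b), applied to $S/N\subset G/N$, shows that $S$ is bounded on $\fg/\fn$. For a small $B$ as in \eqref{nbhd}, the set $BE=BNE$ is $S$-invariant and has measure strictly between $0$ and $1$. This contradicts ergodicity and proves the first assertion.

Next let $F$ be unbounded, and write $\tE=\tE(F,U)$. Replacing $F$ by its closure does not change $\tE$. Suppose that some $g\in F$ generates an unbounded group. Then $g^j\to\infty$, so $\tE\subset E_g(U)$. Take $V$ from Proposition \ref{local}. Since $f\tE\subset\tE$ for $f\in F$, we have
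$$\tE\subset E(F,V)\cup\bigcup_ff^{-1}(V\cap\tE),$$
where $f$ runs through a countable dense subset of $F$. The right hand side is thin.

If there is no such $g$, then $F$ is a closed group, and $\Ad(F)$ is bounded by Lemma \ref{elliptic}(a). So $F$ acts by isometries of a suitable complete metric. By ergodicity all orbits are dense. Balls of a given radius centered on one orbit have equal measure, so $X$ is compact. Hence $X=\bigcup_{f\in F_1}f^{-1}U$ for a finite set $F_1\subset F$. For all $x\in X$ and $f\in F$ the set $F_1fx$ then meets $U$, and so $\tE$ is empty.
\end{proof}

\section{Covering and counting on the space of lattices}\label{s7}

In this section and the next we assume \eqref{setup}. Put $\chi=m+n$ and $p=mn$, and let $I=[0,1]^p\subset M_{m,n}$. In this section all constants depend only on $m,n$ unless we say otherwise. Recall that $g_th_sg_{-t}=h_{e^{\chi t}s}$.

Let $\widetilde H$ be the group of block lower triangular matrices in $G$, and let $\tB(\rho)$ be its ball of radius $\rho$ around $e$. For $t\ge0$ we have $g_t\tB(\rho)g_{-t}\subset\tB(\rho)$. Therefore $\tB(\rho)W_T\subset(\partial_\rho W)_T$ for any $W\subset X$.

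Let $\ell(x)$ be the maximum of $0$ and $-\log\|\mathbf v\|$, where $\mathbf v$ is a shortest non-zero vector of the lattice $x$ in the Euclidean norm. The function $\ell$ is $1$-Lipschitz, and $\mu\{\ell>R\}\ll e^{-R}$ by Siegel's formula. The injectivity radius at $x$ is $\gg e^{-O(\ell(x))}$ by \cite[Lemma 7.2]{KM1}. Effective equidistribution of horospheres (\cite[Theorem 2.5]{KM1}, going back to \cite{KMa}) thus gives $C_0,\lambda_0,l>0$ such that
\begin{equation}\label{eep}
\Big|\int f(s)\psi(g_th_sx)\,ds-\int f\,ds\int\psi\,d\mu\Big|\ll\|f\|_{C^l}\|\psi\|_{C^l}e^{-\lambda_0t}
\end{equation}
for all smooth $f$ supported in $I$, all smooth $\psi$ with bounded derivatives, and all $t\ge C_0(1+\ell(x))$.

The point of the next lemma is that no regularity of the set $A$ is needed. This is what allows $T$ in Theorem \ref{two} to be arbitrarily large.

\begin{lem}\label{couple}
There is $C_1\ge1$ such that for any open or closed $A\subset X$, $0<\rho<1/2$, $x\in X$ and $t\ge C_1(\ell(x)+\log(1/\rho))$,
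\begin{align}
\Leb\{s\in I:g_th_sx\in\tB(\rho)A\}&\ge\mu(A)-\rho,\label{low}\\
\Leb\{s\in I:g_th_sx\in A\}&\le\mu(\tB(\rho)A)+\rho.\label{up}
\end{align}
\end{lem}

\begin{proof}
Let $\eta$ be a small constant multiple of $\rho$. Take a smooth probability density $\theta$ on the $\eta$-ball in $G$ with $\|\theta\|_{C^l}\ll\eta^{-d-l}$, and put
$$\psi(y)=\int_G\int_I1_A(h_u\gamma y)\,du\,\theta(\gamma)\,d\gamma.$$
Then $0\le\psi\le1$, $\int\psi\,d\mu=\mu(A)$ and $\|\psi\|_{C^l}\ll\eta^{-d-l}$.

For $\gamma=\left(\begin{smallmatrix}\gamma_1&\gamma_2\\\gamma_3&\gamma_4\end{smallmatrix}\right)$ in the $\eta$-ball and $u\in I$ we have $h_u\gamma=bh_v$, where $b\in\tB(\rho)$ and $v=(\gamma_1+u\gamma_3)^{-1}(\gamma_2+u\gamma_4)$. The map $u\mapsto v$ is $O(\eta)$-close to the identity in $C^1(I)$. Hence
$$\psi(y)\le\Leb\{v\in I:h_vy\in\tB(\rho)A\}+O(\eta).$$
Substitute $y=g_th_sx$ and integrate over $s\in I$. Since $h_vg_th_s=g_th_{s+e^{-\chi t}v}$, the left hand side of \eqref{low} is at least
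$$\int_I\psi(g_th_sx)\,ds-O(\eta+e^{-\chi t}).$$
Apply \eqref{eep} to a function $0\le f\le1_I$ with $\int f\ge1-\eta$ and $\|f\|_{C^l}\ll\eta^{-l}$. It shows that the last integral is at least $\mu(A)-\eta-O(\eta^{-d-2l}e^{-\lambda_0t})$. This proves \eqref{low} for large $C_1$. The argument works for any Borel set $A$, with outer measure if need be, and applying it to $X\ssm\tB(\rho)A$ gives \eqref{up}.
\end{proof}

\begin{lem}\label{moment}
There is $\alpha>0$ such that $\int_Ie^{\alpha\ell(g_th_sx)}\,ds\ll1$ whenever $t\ge2C_1(\ell(x)+1)$.
\end{lem}

\begin{proof}
By \eqref{up} with $\rho=e^{-t/(2C_1)}$, the set $\{s\in I:\ell(g_th_sx)>R\}$ has measure $\ll e^{-R}+e^{-t/(2C_1)}$. It is empty unless $R\ll t$. So its measure is $\ll e^{-2\alpha R}$ for a suitable $\alpha>0$.
\end{proof}

Fix $x\in X$. A dyadic cube $Q\subset I$ can be written as $s_Q+e^{-\chi t_Q}I$. Put $x_Q=g_{t_Q}h_{s_Q}x$. Then
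\begin{equation}\label{rescale}
g_{t_Q+t}h_sx=g_th_{s'}x_Q\qquad\text{for }s=s_Q+e^{-\chi t_Q}s'.
\end{equation}
Below we write $L=\log(1/\rho)$ and $E=E(F_a^+,U)$. Note that $\tE(F_a^+,U)$ is a countable union of sets $g_{-t}E$, $t\in\cT$.

\begin{proof}[Proof of Theorem \ref{two}(a)]
Put $q=\mu((\sigma_\rho U)_T)$. We may assume that $q>\rho$. Let $\delta$ be the right hand side of the inequality in (a). We first show that $Z=\{s\in I:h_sx\in E\}$ has dimension at most $p-\delta$.

Given a dyadic cube $Q$, choose $w$ with
$$t_Q+w\in\cT,\qquad0\le w-2C_1(\ell(x_Q)+L+1)\le a.$$
Thus we wait longer when $x_Q$ is higher in the cusp. Let $\tau$ be the least multiple of $\chi^{-1}\log2$ with $\sqrt p\,e^{-\chi(\tau-w-T)}\le\rho/2$. Then
$$\tau\le T+2C_1\ell(x_Q)+C_2(a+L).$$
The \emph{children} of $Q$ are its dyadic subcubes $Q'$ with $t_{Q'}=t_Q+\tau$. Two points of the same child have orbits within $\rho/2$ of each other up to time $t_Q+w+T$. So a child containing a point $s$ with $g_{t_Q+w}h_sx\in\tB(\rho/2)(\sigma_\rho U)_T$ is disjoint from $Z$. By \eqref{low} and \eqref{rescale}, the proportion of children meeting $Z$ is at most $1-q+\rho/2$.

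Put $\beta=2C_1\chi\delta$. If $C$ is large, then $\beta\le\alpha$, and by convexity $e^{\beta y}-1\le(\beta/\alpha)e^{\alpha y}$ for $y\ge0$. By Lemma \ref{moment}, \eqref{rescale} and the Lipschitz property of $\ell$, the average of $e^{\beta\ell(x_{Q'})}-1$ over all children is therefore at most $C_3\delta$. Define
$$\Phi(Q)=e^{-\chi t_Q(p-\delta)}e^{\beta\ell(x_Q)}.$$
Summing over the children that meet $Z$, we obtain
\begin{align*}
\sum_{Q'}\frac{\Phi(Q')}{\Phi(Q)}&\le e^{\delta\chi\tau-\beta\ell(x_Q)}\big(1-q+\rho/2+C_3\delta\big)\\
&\le\exp\Big(\delta\big(\chi T+\chi C_2(a+L)+C_3\big)-q+\rho\Big)\le1,
\end{align*}
provided $C$ is large. Iterating from $Q=I$, we get arbitrarily fine covers of $Z$ by cubes with $\sum e^{-\chi t_Q(p-\delta)}\le\Phi(I)$. Hence $\dim Z\le p-\delta$. As $x$ is arbitrary, countable stability gives (a) for subsets of $M_{m,n}$.

If $b\in\tB(\rho/2)$ and $bh_sx\in E$, then $h_sx\in E(F_a^+,\sigma_{\rho/2}U)$. Apply what we have proved to $\sigma_{\rho/2}U$ and $\rho/2$, noting that $\sigma_{\rho/2}\sigma_{\rho/2}U\supset\sigma_\rho U$. The maps $(b,s)\mapsto bh_sx$ are local diffeomorphisms, and $\dim(\tB(\rho/2)\times Z')\le\dim\widetilde H+\dim Z'$ for any $Z'$. This gives (a) in $X$, after doubling $C$.
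\end{proof}

For the opposite bound we use a two-step recursion of the kind found in \cite{PS}. A hypothetical efficient cover is treated as an additional family of obstacles.

\begin{proof}[Proof of Theorem \ref{two}(b)]
Choose $R\ll L$ with $\mu\{\ell>R-2\}\le\rho/2$. Let $\vre_k$ be the largest power of $2$ not exceeding $\rho e^{-\chi kT}/(2\sqrt p)$, and let $\cD_k$ be the partition of $[0,1)^p$ into half-open dyadic cubes of side $\vre_k$. Points of the same cube of $\cD_k$ have orbits less than $\rho/2$ apart up to time $kT$.

Call $Q\in\cD_k$ \emph{forbidden} if it contains a point $s$ with $g_{(k-1)T}h_sx\in U_T$ or $\ell(g_{kT}h_sx)>R$. All points $s$ of a forbidden cube satisfy
$$g_{(k-1)T}h_sx\in A:=(\partial_{\rho/2}U)_T\cup g_{-T}\{\ell>R-1\},$$
and $\mu(\tB(\rho/2)A)+\rho/2\le q$. Fix $k_0$ with $k_0T\ge C_1(\ell(x)+\log(2/\rho))$. By \eqref{up}:
\begin{itemize}
\item[(i)] for $k>k_0$, the forbidden cubes of $\cD_k$ have total measure at most $q$.
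\end{itemize}
If $Q\in\cD_{k-2}$ is not forbidden, then $t_Q=(k-2)T+O(L)$ and $\ell(x_Q)\ll L$. For large $C$ we then have $(k-1)T-t_Q\ge C_1(\ell(x_Q)+\log(2/\rho))$. So by \eqref{up} and \eqref{rescale}:
\begin{itemize}
\item[(ii)] the forbidden cubes of $\cD_k$ fill a proportion at most $q$ of any non-forbidden $Q\in\cD_{k-2}$.
\end{itemize}

Put
$$\lambda=1-q-2q^2,\qquad\gamma=1-\lambda-q/\lambda,\qquad\delta=\frac{-\log\lambda}{\chi T}.$$
Since $q\le1/5$, we have $\gamma>0$ and $-\log\lambda\le q+4q^2$; also $\delta<p$. We claim that $Z=\{s\in I:g_{k_0T}h_sx\in E\}$ has positive $(p-\delta)$-dimensional Hausdorff measure.

If not, cover $Z$ by open balls of radii $r_i\le\vre_{k_0+1}$ with $\sum r_i^{p-\delta}$ as small as we like. A ball with $\vre_{k+1}<r_i\le\vre_k$ meets at most $3^p$ cubes of $\cD_k$. Let $O_k$ be the union of all cubes of $\cD_k$ arising in this way. For such a ball $\lambda^{-k}\vre_k^p\asymp_{\rho,T}r_i^{p-\delta}$, so we can arrange that $\Leb(O_k)\le\gamma\lambda^k$ for all $k>k_0$.

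Put $S_{k_0-1}=S_{k_0}=[0,1)^p$. For $k>k_0$ obtain $S_k$ from $S_{k-1}$ by removing $O_k$ and the forbidden cubes of $\cD_k$. By (i) for $k\le k_0+2$ and by (ii) afterwards, the numbers $v_k=\Leb(S_k)$ satisfy
$$v_k\ge v_{k-1}-qv_{k-2}-\gamma\lambda^k.$$
It follows by induction that $v_k\ge\lambda v_{k-1}$ and $v_k\ge\lambda^k$. Indeed, these hold for $k=k_0$, and if they hold for $k-1$, then $v_k\ge(1-q/\lambda-\gamma)v_{k-1}=\lambda v_{k-1}$. So the nested compact sets $\overline{S_k}$ have a common point. It belongs to $Z$ because $U_T$ is open, and it lies in none of the open balls. This contradiction proves the claim, and with it (b) for subsets of $M_{m,n}$.

The same $k_0$ can be used for all points $bx$, $b\in\tB(1)$. By Marstrand's slicing inequality (see \cite{KMa}), the set of $(s,b)$ with $g_{k_0T}h_sbx\in E$ has dimension at least $p-\delta+\dim\widetilde H=d-\delta$. This gives (b) in $X$.
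\end{proof}

\section{Theorem \ref{two} $\Rightarrow$ applications}\label{s8}

We need an estimate for short returns.

\begin{lem}\label{returns}
Let $\{u_v\}$ be a one-parameter subgroup of the unstable or the stable horospherical subgroup of $g_1$, with generator of norm one. Let $W\subset X$ be open, and suppose that $\Leb\{v\in[0,1]:u_vy\in W\}\le C'\vre$ for all $y\in X$. Then for $t\ge0$
$$\mu(W\cap g_{-t}W)\le C'\mu(\partial_\vre W)\,(e^{-\chi t}+\vre).$$
\end{lem}

\begin{proof}
In the unstable case the left hand side equals
$$\int_X\frac1\vre\int_0^\vre1_W(u_vy)\,1_W(u_{e^{\chi t}v}\,g_ty)\,dv\,d\mu(y).$$
The inner average vanishes unless $y\in\partial_\vre W$, and it never exceeds $C'\vre(1+\vre e^{\chi t})/(\vre e^{\chi t})$. In the stable case reverse the time.
\end{proof}

\begin{proof}[Proof of Corollary \ref{holes}]
We apply Theorem \ref{two} with
$$\rho=\vre^{d+1},\qquad J=\lceil\log^2(1/\vre)\rceil,\qquad T=aJ.$$
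Then $\log(1/\rho)=o(T)$ and $J\vre\to0$. Implied constants may now depend on $a$, $S$ and $z$.

(a) We have $\mu((\partial_{\vre+\rho}S)_T)\ll J\vre^{d-k}$, which gives the upper bound. The vector fields coming from $\fh$ and $\fh^-$ generate $\fg$, so one of them is not tangent to $S$ at some interior point. Let $S'\subset S$ be a small $k$-dimensional disc around that point. In a flow box of this vector field one sees that $W=\partial_{\vre/2}S'$ satisfies the hypothesis of Lemma \ref{returns}, with $C'$ independent of $\vre$. Also $\mu(\partial_\vre W)\asymp\mu(W)\asymp\vre^{d-k}$. So for a large fixed $j_0$ and small $\vre$,
$$\sum_{j=1}^J\mu(W\cap g_{-ajj_0}W)\le\mu(W)/2.$$
Inclusion--exclusion over the times in $aj_0\Z$ gives $\mu(W_T)\ge J\mu(W)/(2j_0)$. Since $W\subset\sigma_\rho\partial_\vre S$, the lower bound follows.

(b) Let $W=B(z,\vre\pm\rho)$, so that $\mu(W)\sim\mu(B(z,\vre))$. It suffices to prove that $\mu(W_T)=(\vartheta(z)+o(1))J\mu(W)$. Splitting $W_T$ according to the time of the last visit to $W$, we get
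$$\mu(W_T)=\sum_{i=0}^{J-1}\mu\Big(W\ssm\bigcup_{j=1}^ig_{-aj}W\Big).$$
Lemma \ref{returns} applies to $W$. Hence, for any fixed $j_0$,
$$\frac{\mu(W_T)}{J\mu(W)}=\frac{\mu\big(W\ssm\bigcup_{j=1}^{j_0}g_{-aj}W\big)}{\mu(W)}+O\big(e^{-\chi aj_0}+J\vre+j_0/J\big).$$
For small $\vre$, only those $j\le j_0$ with $g_{aj}z=z$ contribute to the union. For them $g_{aj}\exp(\xi)z=\exp(\Ad(g_{aj})\xi)z$. In exponential coordinates rescaled by $1/\vre$, the ball $W$ converges to $\mathfrak B$. The function $t\mapsto\|\Ad(g_t)\xi\|^2$ is convex, so $\mathfrak B\cap\Ad(g_{-i\tau})\mathfrak B\subset\mathfrak B\cap\Ad(g_{-\tau})\mathfrak B$ for $i\ge1$. Thus for large $j_0$ the first term on the right tends to $\vartheta(z)$ as $\vre\to0$. It remains to let $j_0\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{di}]
Let $\Delta(x)=\max_{\mathbf v\in x\ssm\{0\}}\log(1/\|\mathbf v\|_\infty)$. This is a non-negative Lipschitz function on $X$. Put $U(r)=\{\Delta<r\}$ and $Z(r)=\{s:h_s\Z^\chi\in\tE(F_0^+,U(r))\}$. Take $r=\frac m\chi\log\frac1c\asymp1-c$. The substitution $N=e^{mt-r}$ turns the inequalities defining $\mathbf{DI}_{m,n}(c)$ into
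$$e^{nt}\|s\mathbf q-\mathbf p\|_\infty<e^{-r},\qquad0<e^{-mt}\|\mathbf q\|_\infty\le e^{-r}.$$
Hence $Z(2r)\subset\mathbf{DI}_{m,n}(c)\subset Z(r/2)$. With
$$\phi(r):=r^{(\chi-1)(\chi+2)/2}\big(\log(1/r)\big)^{\chi(\chi-1)/2},$$
it is therefore enough to show that $\codim Z(2r)\asymp\phi(r)/r$ as $r\to0$.

By \cite[Theorem 1.3]{KSY}, $\mu\{\Delta\le r\}\asymp\phi(r)$. Let $W$ be the set of lattices with $\Delta\le r$ that have a vector in $(1-\frac r{2\chi},1+\frac r{2\chi})\times(-\sqrt r,\sqrt r)^{\chi-1}$. By \cite[\S2]{SY}, $\mu(W)\asymp\phi(r)$ as well. We use Theorem \ref{two} with $a=0$ and $\rho=r^{\chi^2}$.

First take $T=C\log(1/\rho)$. The set $(\partial_\rho U(2r))_T$ is covered by $\lceil T/r\rceil$ translates of a set $\{\Delta\le O(r)\}$. So its measure is $\ll T\phi(r)/r$, and part (b) gives $\codim Z(2r)\ll\phi(r)/r$.

Next take $T=\frac1{4m}\log(1/r)$, and use the disjointness observed in \cite{SY}. For $2r\le t\le T$, the matrix $g_{-t}$ maps the above box into $\{\|\mathbf v\|_\infty<e^{-r}\}$, so $g_{-t}W\cap W=\varnothing$. The sets $g_{-2jr}W$ with $0\le2jr<T$ are thus pairwise disjoint. They lie in $(\sigma_\rho U(2r))_T$, which therefore has measure $\gg T\phi(r)/r$. Part (a) gives $\codim Z(2r)\gg\phi(r)/r$.
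\end{proof}

\section{Concluding remarks}

\subsection{Small balls in continuous time}
For the flow \eqref{setup} the codimension of $\tE(F_0^+,B(z,\vre))$ has order $\vre^{d-1}$, which is larger than the measure of the ball. To see this, take $a>0$ so small that $S=\{g_{-t}z:0\le t\le a\}$ is an embedded arc. The set in question equals $\tE(F_a^+,U)$, where $U=\bigcup_{0\le t\le a}g_{-t}B(z,\vre)$ lies between two neighborhoods of $S$ of radius $\asymp\vre$. Now apply Corollary \ref{holes}(a).

\subsection{Effective bounds for other actions}
The proof of Theorem \ref{main} relies on compactness and on Ratner's theorems, and gives no explicit codimension. The proof of Theorem \ref{two} uses the fact that $g_t$ expands all unstable directions at the same rate. We do not know the analogue of Corollary \ref{holes}(b) for flows with several expansion rates.

\subsection{Disconnected groups}
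We assumed, as in \cite{KM3}, that $G$ is connected. For one-parameter semigroups this is no restriction, since ergodicity then forces $X$ to be a homogeneous space of the identity component. For general semigroups in disconnected groups, $N_g$ need not be normal in $G$, and Step 2 in \S\ref{s6} does not apply. We leave that case open.

\end{document}
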